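\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\R{\mathbb R}
\def\H{\mathcal H}
\def\cC{\mathcal C}
\def\cQ{\mathcal Q}
\def\cP{\mathcal P}
\def\dbar{\overline\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\title{Characterization of the Removable Sets of Critical Dimension for H\"older continuous quasiregular mappings in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha\in(0,1)$, $K>1$ and $d=2\frac{1+\alpha K}{1+K}$. Compact sets with $\H^d(E)=0$ are removable for $\alpha$-H\"older continuous $K$-quasiregular mappings, and some sets with $0<\H^d(E)<\infty$ are not. We characterize the removable sets among all compact sets of $\sigma$-finite $\H^d$ measure. The criterion is a condition on the Beurling transform of Hausdorff measure, and it depends on $\alpha$ and $K$ only through $d$. It also characterizes the extremal sets for the quasiconformal distortion of Hausdorff measures, and it forces round circles to appear in their tangents. Finally, we show that for $K>1$ removability for H\"older, $BMO$ or bounded $K$-quasiregular mappings is not invariant under affine maps.
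\end{abstract}

\section{Introduction}

Fix $\alpha\in(0,1)$, and write $\Lip_\alpha(\C)$ for the class of functions satisfying $|f(z)-f(w)|\le C|z-w|^\alpha$ when $|z-w|<1$. The compact sets that can carry singularities of an analytic function in this class were identified by Dol\v zenko \cite{Do}: they are those with $\H^{1+\alpha}(E)>0$.

We study the corresponding problem for $K$-quasiregular mappings. These are the $W^{1,2}_{loc}$ solutions of $\dbar f=\mu\,\partial f$ with $|\mu|\le k=\frac{K-1}{K+1}$, and the homeomorphic ones are called $K$-quasiconformal. A compact set $E$ is \emph{removable for $\alpha$-H\"older continuous $K$-quasiregular mappings} when each $f\in\Lip_\alpha(\C)$ that is $K$-quasiregular off $E$ is $K$-quasiregular in $\C$. Removability for $BMO$ and for bounded mappings is defined in the same way.

After earlier work in \cite{KM,KZ}, Clop \cite{C,C2} found the critical dimension to be
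$$d=2\,\frac{1+\alpha K}{1+K}.$$
Sets with $\H^d(E)=0$ are removable, and there are nonremovable sets of any larger dimension. Clop and Uriarte-Tuero \cite{CU} then constructed a nonremovable set with $0<\H^d(E)<\infty$. It is a very special Cantor set, taken from \cite{Ur} and built from nearly complete packings of disks by disks. This leaves open which sets of finite $\H^d$ measure are removable, a question whose counterpart for bounded analytic functions is answered by David's theorem \cite{Da} on sets of finite length. In this paper we answer it.

Let $\nu$ be a finite positive measure supported on a compact set of zero area. Off its support, and so almost everywhere, we can define the Beurling transform
$$S\nu(z)=-\frac1\pi\int\frac{d\nu(w)}{(z-w)^2}.$$
For a point mass, the set $\{|S\nu|>s\}$ has area exactly $\|\nu\|/s$. We call $\nu$ \emph{saturating} if
\begin{equation}\label{sat}
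\sup_{T>1}\ \int_1^T\left(\frac{\|\nu\|}{s}-\big|\{|S\nu|>s\}\big|\right)ds<\infty .
\end{equation}
The integral is always bounded below (Theorem \ref{identity}). Thus \eqref{sat} says that $S\nu$ is as large as it can be. Our main result is the following.

\begin{thm}\label{main}
Let $\alpha\in(0,1)$, $K>1$ and $d=2\frac{1+\alpha K}{1+K}$, and let $E\subset\C$ be a compact set of $\sigma$-finite $\H^d$ measure. Then $E$ is nonremovable for $\alpha$-H\"older continuous $K$-quasiregular mappings if and only if it contains a compact set $F$ such that $0<\H^d(F)<\infty$ and $\H^d|_F$ is saturating. The same is true for $BMO$ $K$-quasiregular mappings, with $d=\frac2{K+1}$.
\end{thm}

No quasiconformal mapping appears in the criterion. In particular, all pairs $(\alpha,K)$ with $K>1$ and the same $d$ have the same removable sets of $\sigma$-finite $\H^d$ measure. The case $K=1$ is different, since then every set with $\H^d(E)>0$ is nonremovable. We do not characterize removability for sets of non-$\sigma$-finite measure.

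Behind Theorem \ref{main} lies the equality case of Astala's theorem. Put
$$t'=\frac{2Kt}{2+(K-1)t},\qquad 0<t<2 .$$
Astala \cite{A} proved that a $K$-quasiconformal mapping $\phi$ sends sets of dimension $t$ to sets of dimension at most $t'$. Lacey, Sawyer and Uriarte-Tuero \cite{LSU} proved that $\H^t(E)=0$ implies $\H^{t'}(\phi(E))=0$, and by \cite{ACTUV} finiteness of the measure is preserved too. The example in \cite{Ur} has $\H^t(E)<\infty$ and $\H^{t'}(\phi(E))>0$, whereas lines are known to be distorted less \cite{Sm}. We determine all the extremal sets.

\begin{thm}\label{extremal}
Let $0<t<2$, and let $E\subset\C$ be a compact set of $\sigma$-finite $\H^t$ measure. The following are equivalent.
\begin{itemize}
\item[(a)] For some $K>1$ there is a $K$-quasiconformal $\phi:\C\to\C$ with $\H^{t'}(\phi(E))>0$.
\item[(b)] For every $K>1$ there is such a mapping, which in addition belongs to $\Lip_{t/t'}(\C)$.
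\item[(c)] There is a compact $F\subset E$ such that $0<\H^t(F)<\infty$ and $\H^t|_F$ is saturating.
\end{itemize}
\end{thm}

Condition (c) is very rigid. The next result shows that the round disks in \cite{Ur,CU} cannot be avoided.

\begin{thm}\label{circles}
Let $E$ satisfy the conditions of Theorem \ref{extremal}. Then for each $x$ in a subset of $E$ of positive $\H^t$ measure there are radii $r_n\to0$ and a circle $\Gamma$ such that $\dist\big(z,(E-x)/r_n\big)\to0$ for all $z\in\Gamma$.
\end{thm}

For instance, a compact set of $\sigma$-finite $\H^d$ measure is removable in Theorem \ref{main} if it is uniformly disconnected, or lies on a Lipschitz graph, or lies in $A\times\R$ with $A$ porous.

One might hope for a criterion in terms of Hausdorff measures or Riesz capacities, like the sufficient conditions for bounded mappings in \cite{ACMOU,TU}. For $K=1$ removability is indeed a bilipschitz invariant, by \cite{Do}, by \cite{K,Kr} for $BMO$, and by Tolsa's theorem \cite{T} for bounded functions. For $K>1$ no characterization of this kind exists.

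\begin{thm}\label{affine}
Let $K>1$, and let $A$ be an $\R$-linear automorphism of $\C$ which is not a similarity. For each of the classes of bounded, $BMO$ and $\alpha$-H\"older continuous $K$-quasiregular mappings, there is a nonremovable compact set $E$ such that $A(E)$ is removable.
\end{thm}

The proof of Theorem \ref{main} has three parts. First, we write the integral in \eqref{sat} as a sum of two nonnegative square functions, up to a bounded error. For this we combine an obstacle problem with the $L^2$ isometry of $S$. That combination has recently been used to prove weak type inequalities \cite{OSS,BHV}; here we need the exact remainder, at all levels at once. Second, we pass from $S\nu$ to quasiconformal mappings and back. The link between area distortion and $S$ goes back to Gehring and Reich \cite{GR}, and we use the holomorphic deformations of Astala \cite{A} and of Eremenko and Hamilton \cite{EH}, keeping track of the defect in Harnack's inequality. Third, we need the H\"older exponent $t/t'$. In \cite{CU} it was computed for one explicit mapping. We show that any extremal mapping can be modified so as to have this exponent, with no increase of $K$.

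As for notation, $|A|$ is area, $\H^t_\infty$ is Hausdorff content, $r(D)$ is the radius of a disk, and $\ell(Q)$ is the side of a square. Dyadic squares are half-open. We write $\delta_\phi(A)=\diam\phi(A)$, and $J_\phi$ for the Jacobian. A measure has \emph{growth $t$} if $\nu(D)\le C\,r(D)^t$ for all disks $D$. The constants in $\lesssim$ and $\simeq$ may depend on $K$, $t$, $\alpha$ and, unless we say otherwise, on the measure and the mapping fixed at the start of a proof.

Section \ref{basic} collects known estimates. Sections \ref{distr}, \ref{constr} and \ref{holder} contain the three parts just described, and Section \ref{tangents} studies tangent measures. Theorems \ref{main}, \ref{extremal} and \ref{circles} are proved in Section \ref{proofs}, and Theorem \ref{affine} in Section \ref{last}.

\section{The basic estimates}\label{basic}

All our quasiconformal mappings are defined on $\C$. They and their inverses are quasisymmetric, with control depending only on $K$. Thus, for a disk or a square $D$, we have $\delta_\phi(2D)\lesssim\delta_\phi(D)$, and $\phi(D)$ lies between two disks of radii comparable to $\delta_\phi(D)$. We use this without comment. The following three inequalities are due to \cite{A}, \cite{LSU} and \cite[Theorem 1.2]{ACTUV}, respectively.

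\begin{thm}
Let $\phi$ be $K$-quasiconformal, $D$ a closed disk and $0<t<2$. Then
\begin{equation}\label{area}
\frac{|\phi(Y)|}{|\phi(D)|}\lesssim\left(\frac{|Y|}{|D|}\right)^{1/K}
\end{equation}
for measurable $Y\subset D$, and for compact $Y\subset D$,
\begin{align}
\frac{\H^{t'}_\infty(\phi(Y))}{\delta_\phi(D)^{t'}}&\lesssim\left(\frac{\H^t_\infty(Y)}{r(D)^t}\right)^{\frac{t'}{Kt}},\label{content}\\
\frac{\H^{t'}(\phi(Y))}{\delta_\phi(D)^{t'}}&\lesssim\left(\frac{\H^t(Y)}{r(D)^t}\right)^{\frac{t'}{Kt}}.\label{measure}
\end{align}
The constants depend only on $K$ and $t$.
\end{thm}

Let $\cC\nu=\frac1{\pi z}*\nu$ be the Cauchy transform. If $|\mu|\le k$ and $\mu$ vanishes outside a disk $D_0$, the \emph{principal solution} is the $K$-quasiconformal mapping with coefficient $\mu$ and $\phi(z)=z+O(1/z)$ at infinity. We need the following facts from \cite{AIM}. One has $\phi=z+\cC(\dbar\phi)$ and $|\phi(D_0)|\le|D_0|$. For fixed $D_0$ these mappings form a compact family under uniform convergence. They depend continuously on $\mu\in L^\infty$, and holomorphically on holomorphic parameters in $\mu$. By Bojarski's theorem there is $p=p(K)>1$ such that
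\begin{equation}\label{boj}
\int_YJ_\phi^{\,p}\,dA\le C(K)\,|Y|\qquad\text{if $\mu=0$ outside $Y$.}
\end{equation}
Lastly, any quasiconformal $\phi$ and the principal solution for $\mu_\phi\chi_{D_0}$ differ by a map conformal in $\phi(D_0)$, which is bilipschitz on compact subsets. So in local questions we may assume that $\phi$ is principal.

We also use Frostman's Lemma and the density theorems for Hausdorff measures \cite{M}, and the following classical fact (see \cite[Section 4]{CU}).

\begin{lemma}\label{cauchy}
If $0<\beta<1$ and $\nu$ is a compactly supported complex measure such that $|\nu|$ has growth $1+\beta$, then $\cC\nu$ is bounded and belongs to $\Lip_\beta(\C)$.
\end{lemma}

\section{The calculation of the distribution function of $S\nu$}\label{distr}

In this section $\nu$ is supported on a compact set of zero area. Condition \eqref{sat} is unchanged when $\nu$ is multiplied by a positive constant, so we take $\|\nu\|=1$.

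We use the partial balayage of $\nu$, for which we refer to \cite[Section 2]{GS}. For each $s>0$ there is a smallest function $u_s\ge0$ with $\Delta u_s\le s-\nu$. Its lower semicontinuous representative has compact support, and
\begin{equation}\label{bal}
\Delta u_s=s\chi_{\Omega_s}-\nu,\qquad\text{where }\Omega_s=\{u_s>0\}.
\end{equation}
So $\Omega_s$ is a bounded open set of area $1/s$. By minimality, $u_s$ is nonincreasing and convex in $s$, and the sets $\Omega_s$ decrease. Since $u_s\le u_1\chi_{\Omega_s}$ for $s\ge1$, we have $u_s\to0$ in $L^1$, and hence
\begin{equation}\label{weak}
s\chi_{\Omega_s}\,dA\to\nu\quad\text{weakly as }s\to\infty .
\end{equation}
Off $\supp\nu$ the function $u_s$ is in $W^{2,2}_{loc}$, and $4\partial^2u_s=sS\chi_{\Omega_s}-S\nu$. Its second derivatives vanish almost everywhere on its zero set. Therefore
\begin{equation}\label{outside}
sS\chi_{\Omega_s}=S\nu\quad\text{a.e. on }\C\setminus\Omega_s .
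\end{equation}
Let $N(z)=\sup\{s:z\in\Omega_s\}$, with $\sup\emptyset=0$, and define
$$I(T)=\int_1^T\!\!\int_{\Omega_s}|S\chi_{\Omega_s}|^2\,dA\,ds,\qquad
II(T)=\int_{\Omega_1\setminus\Omega_T}\frac{(|S\nu|-N)^2}{N}\,dA .$$

\begin{thm}\label{identity}
For $T>1$, both
$$\int_{\Omega_1\setminus\Omega_T}|S\nu|\,dA\qquad\text{and}\qquad\int_1^T\big|\{|S\nu|>s\}\big|\,ds$$
differ from $\log T-\frac12I(T)-\frac12II(T)$ by at most an absolute constant. In particular, $\nu$ is saturating if and only if $I(\infty)+II(\infty)<\infty$.
\end{thm}

\begin{proof}
As $S$ is an isometry of $L^2$, \eqref{outside} gives
\begin{equation}\label{iso}
s^2\int_{\Omega_s}|S\chi_{\Omega_s}|^2\,dA+\int_{\C\setminus\Omega_s}|S\nu|^2\,dA=s .
\end{equation}
Divide by $s^2$ and integrate over $[1,T]$. By Fubini's theorem,
$$I(T)+\int_{\C\setminus\Omega_T}|S\nu|^2\left(\frac1{\max(N,1)}-\frac1T\right)dA=\log T .$$
By \eqref{iso}, both $\int_{\C\setminus\Omega_1}|S\nu|^2$ and $\frac1T\int_{\C\setminus\Omega_T}|S\nu|^2$ are at most $1$. Hence
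$$\int_{\Omega_1\setminus\Omega_T}\frac{|S\nu|^2}N\,dA=\log T-I(T)+O(1).$$
Also $\int_{\Omega_1\setminus\Omega_T}N\,dA=\log T$, because $|\Omega_s|=1/s$. The first assertion now follows from
$$2|S\nu|=\frac{|S\nu|^2}N+N-\frac{(|S\nu|-N)^2}N .$$
The second quantity in the statement is the integral of $g=(\min(|S\nu|,T)-1)_+$. We have $g\le T$ on $\Omega_T$ and $g\le|S\nu|^2$ off $\Omega_1$, while $0\le|S\nu|-g\le1+|S\nu|^2/T$ on $\Omega_1\setminus\Omega_T$. By \eqref{iso}, the two quantities differ by $O(1)$.
\end{proof}

\section{The construction of the extremal mapping $\phi$}\label{constr}

Let $\phi$ be $K$-quasiconformal. We say that a measure $\nu$ is \emph{extremal for $\phi$} if
\begin{equation}\label{star}
\nu(D)^{K-1}\,r(D)^2\lesssim\delta_\phi(D)^{2K}\qquad\text{for all disks }D .
\end{equation}
If $\nu$ also has growth $t$, then $\nu(D)^{K-1+2/t}\lesssim\delta_\phi(D)^{2K}$. That is,
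\begin{equation}\label{growth}
\phi_*\nu\ \text{ has growth }t' .
\end{equation}
In this section we prove the following result, in which dimension plays no role.

\begin{thm}\label{equiv}
Let $K>1$, and let $\nu$ be a nonzero measure supported on a compact set of zero area.
\begin{itemize}
\item[(a)] If $\nu$ is saturating, then some nonzero measure $\nu_0\le\nu$ is extremal for some $K$-quasiconformal mapping.
\item[(b)] If $\nu$ is extremal for some $K$-quasiconformal mapping, then $\nu$ is saturating.
\end{itemize}
\end{thm}

We need two lemmas. The first compares the defect in the area distortion inequality with the defect in its linearization.

\begin{lemma}\label{harnack}
Let $D_0$ be a disk and $A\subset D_0$ an open set. Let $|\mu|\le\chi_{D_0\setminus A}$, and let $\omega$ be a bounded probability density vanishing outside $A$. Let $\phi$ be the principal solution for $k\mu$, and put $L=\int\omega\log(|D_0|\,\omega)\,dA$. Then
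$$\Big(1-\frac1K\Big)L-\int\omega\log J_\phi\,dA\ \simeq\ L-\re\int\mu\,S\omega\,dA .$$
Both sides are nonnegative, and the constants depend only on $K$.
\end{lemma}

\begin{proof}
For $\lambda\in\D$ let $\phi_\lambda$ be the principal solution for $\lambda\mu$. It is conformal in $A$. For $z\in A$, the function $\phi_\lambda'(z)=1+\lambda S\mu(z)+\cdots$ is holomorphic and zero free in $\lambda$. So $h_z(\lambda)=\log J_{\phi_\lambda}(z)$ is harmonic, and $h_z(0)=0$. Moreover $\int\omega\, h_z^+(\lambda)\,dA(z)\le\|\omega\|_\infty|D_0|$. By the mean value property and the Poisson formula, $\sup_{|\lambda|\le\rho}|h_z(\lambda)|$ is $\omega$-integrable for each $\rho<1$. Thus
$$H(\lambda)=L-\int\omega\log J_{\phi_\lambda}\,dA$$
is harmonic, $H(0)=L$, and its derivative at $0$ along the real axis is $-2\re\int\omega S\mu=-2\re\int\mu S\omega$. By Jensen's inequality,
$$-H(\lambda)=\int\omega\log\frac{J_{\phi_\lambda}}{|D_0|\,\omega}\,dA\le\log\frac{|\phi_\lambda(A)|}{|D_0|}\le0 .$$
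Hence $H(\lambda)=\int_{\partial\D}\frac{1-|\lambda|^2}{|\zeta+\lambda|^2}\,dm(\zeta)$ for a positive measure $m$ of mass $L$. The right hand side in the statement equals $\int(1-\re\zeta)\,dm$. The left hand side equals
$$H(k)-\frac{H(0)}K=\frac{2k}K\int\frac{1-\re\zeta}{|\zeta+k|^2}\,dm(\zeta).\qedhere$$
\end{proof}

\begin{lemma}\label{concentration}
Let $\phi_n\to\phi$ locally uniformly, all being $K$-quasiconformal. Suppose that $J_{\phi_n}\ge c\,T_n^{1-1/K}$ on a set $A_n$, with $c>0$ fixed, and that $T_n\chi_{A_n}dA\to\nu_0$ weakly. Then $\nu_0$ is extremal for $\phi$.
\end{lemma}

\begin{proof}
For an open disk $D$, \eqref{area} gives
$$c\,T_n^{1-1/K}|A_n\cap D|\le|\phi_n(A_n\cap D)|\lesssim\delta_{\phi_n}(D)^2\left(\frac{|A_n\cap D|}{|D|}\right)^{1/K}.$$
So $(T_n|A_n\cap D|)^{K-1}r(D)^2\lesssim\delta_{\phi_n}(D)^{2K}$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
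Assume $\|\nu\|=1$, and fix a disk $D_0$ containing $\overline{\Omega_1}$ and $\supp\nu$ in its interior. No constant below depends on $T$.

(a) For $T>1$, let $\mu_T=\overline{S\nu}/|S\nu|$ at the points of $\Omega_1\setminus\Omega_T$ where $S\nu$ is defined and nonzero, and $\mu_T=0$ elsewhere. Let $\phi_T$ be the principal solution for $k\mu_T$. We apply Lemma \ref{harnack} with $A=\Omega_T$ and $\omega=T\chi_{\Omega_T}$, so that $L=\log T+O(1)$. By \eqref{outside} and Theorem \ref{identity},
$$\int\mu_T\,S\omega\,dA=\int_{\Omega_1\setminus\Omega_T}|S\nu|\,dA\ge\log T-C .$$
Hence $g=T^{1/K-1}J_{\phi_T}$ satisfies $\int\omega\log g\,dA\ge-C$. On the other hand, $\int\omega g\,dA=T^{1/K}|\phi_T(\Omega_T)|\lesssim1$ by \eqref{area}. It follows that $\int\omega|\log g|\,dA\lesssim1$. So for a fixed small $c>0$, the set $A_T=\{z\in\Omega_T:g(z)\ge c\}$ has $T|A_T|\ge\frac12$.

Along a sequence $T\to\infty$, the mappings $\phi_T$ converge to a $K$-quasiconformal $\phi$, and $T\chi_{A_T}dA$ converges weakly to a measure $\nu_0$ of mass at least $\frac12$. By \eqref{weak}, $\nu_0\le\nu$. Lemma \ref{concentration} finishes the proof.

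(b) We may assume that the mapping $\phi$ is the principal solution for $k\mu$, with $|\mu|\le\chi_{D_0}$. After this reduction \eqref{star} still holds for small disks. For large $T$, let $Q_j$ be the maximal dyadic squares with $\nu(Q_j)>T|Q_j|$. They are small, they lie in $D_0$, and they carry $\nu$ because $\nu$ is singular. We have $\nu(Q_j)\le4T|Q_j|$, and so by \eqref{star},
\begin{equation}\label{lower}
|\phi(Q_j)|\gtrsim T^{1-1/K}|Q_j| .
\end{equation}
Let $A$ be the union of their interiors, so that $|A|\le1/T$. Let $\psi$ be the principal solution for $k\mu'$, where $\mu'=\mu\chi_{\C\setminus A}$.

We first show that $\psi$ satisfies \eqref{lower} on average. The mapping $\phi\circ\psi^{-1}$ is principal and $K$-quasiconformal, and its coefficient vanishes outside $\psi(A)$. By H\"older's inequality on each $\psi(Q_j)$, and then \eqref{boj} and \eqref{area},
$$\sum_j|\phi(Q_j)|^p\,|\psi(Q_j)|^{1-p}\lesssim|\psi(A)|\lesssim T^{-1/K}.$$
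Write $|\psi(Q_j)|=y_j\,T^{1-1/K}|Q_j|$. Using \eqref{lower} we get $\sum_j\nu(Q_j)\,y_j^{1-p}\lesssim1$, and hence $\sum_j\nu(Q_j)\log y_j\ge-C$ by Jensen's inequality.

Let $D_j$ be the disk concentric with $Q_j$ of radius $\ell(Q_j)/4$, and let $\omega=\sum_j\nu(Q_j)\chi_{D_j}/|D_j|$. On $D_j$ we have $\omega\simeq T$ and, by Koebe's theorem, $J_\psi\simeq y_jT^{1-1/K}$. So $L=\log T+O(1)$ and $\int\omega\log J_\psi\,dA\ge(1-\frac1K)\log T-C$. Lemma \ref{harnack}, applied to $\mu'$, gives
$$\int_{D_0}|S\omega|\,dA\ge\log T-C .$$

It remains to replace $\omega$ by $\nu$. They give the same mass to each $Q_j$. So the usual Calder\'on--Zygmund estimate gives $\int_{\C\setminus A^*}|S\nu-S\omega|\,dA\lesssim1$, where $A^*=\bigcup_j3Q_j$ has area at most $9/T$. Also $\|S\omega\|_2^2\lesssim T$. Since $\min(x,T)\ge x-x^2/T$,
$$\int_{D_0}\min(|S\nu|,T)\,dA\ge\int_{D_0}\min(|S\omega|,T)\,dA-C\ge\log T-C .$$
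The left hand side is at most $|D_0|+\int_1^T|\{|S\nu|>s\}|\,ds$, which proves \eqref{sat}.
\end{proof}

\section{The improvement of the H\"older exponent of $\phi$}\label{holder}

A general $K$-quasiconformal mapping is only H\"older continuous with exponent $1/K$, which is less than $\beta=t/t'$. The goal of this section is the following result, valid for all compact sets.

\begin{thm}\label{regular}
Let $K>1$ and $0<t<2$. Let $E$ be compact, and suppose that $\H^{t'}(\phi(E))>0$ for a $K$-quasiconformal mapping $\phi$. Then there is a $K$-quasiconformal mapping $\psi\in\Lip_{t/t'}(\C)$ with $\H^{t'}(\psi(E))>0$.
\end{thm}

Write $\theta_\phi(Q)=\delta_\phi(Q)/\ell(Q)^{\beta}$. We first show that the squares where $\theta_\phi$ is large have small content. The selection in the proof is a variant of the packing constructions in \cite{LSU}.

\begin{lemma}\label{bad}
Let $\phi$ be $K$-quasiconformal, $R$ a dyadic square and $M>0$. Let $\cQ$ be a disjoint family of dyadic subsquares of $R$ with $\theta_\phi(Q)\ge M$. Then there is a disjoint family $\cP$ of dyadic subsquares of $R$ such that each $Q\in\cQ$ lies in some $P\in\cP$, and
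$$\sum_{P\in\cP}\ell(P)^t\le C(K,t)\,M^{-t'}\delta_\phi(R)^{t'} .$$
\end{lemma}

\begin{proof}
All constants here depend only on $K$ and $t$. Call a finite subfamily $\{Q_j\}$ of $\cQ$ \emph{sparse} if $\sum_{Q_j\subset P}\ell(Q_j)^t\le\varepsilon\,\ell(P)^t$ for every dyadic $P\subset R$ containing at least two of its members. We claim that, for a suitable $\varepsilon=\varepsilon(K,t)\in(0,1)$, sparse families satisfy
\begin{equation}\label{sparse}
\sum_j\delta_\phi(Q_j)^{t'}\lesssim\delta_\phi(R)^{t'} .
\end{equation}
Let $c(Y)$ be the infimum of $\sum_i\delta_\phi(P_i)^{t'}$ over all covers of $Y$ by dyadic squares, so that $c(Y)\simeq\H^{t'}_\infty(\phi(Y))$. Let $X=\bigcup_j\frac12\overline{Q_j}$. If $P\subset R$ contains at least two $Q_j$, then \eqref{content} gives $c(X\cap P)\le\frac12\delta_\phi(P)^{t'}$, provided $\varepsilon$ is small. So nearly optimal covers of $X\cap P$ use neither $P$ nor its ancestors. Hence $c(X\cap P)$ is the sum of $c(X\cap P')$ over the four children $P'$ of $P$. Descending from $R$, we obtain
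$$\delta_\phi(R)^{t'}\ge c(X)=\sum_jc\big(\tfrac12\overline{Q_j}\big)\gtrsim\sum_j\delta_\phi(Q_j)^{t'},$$
which is \eqref{sparse}.

Now run through $\cQ$ in order of nonincreasing side, and select a square whenever adding it to those already selected gives a sparse family. By \eqref{sparse}, the sum of $\ell(Q)^t$ over all selected squares is at most $CM^{-t'}\delta_\phi(R)^{t'}$. Suppose that $Q$ is rejected, and let $P\subset R$ be a square for which sparseness fails. Then $P$ contains $Q$ and a selected square at least as large as $Q$. Therefore
$$\sum_{\text{selected }Q'\subset P}\ell(Q')^t\ge\frac\varepsilon2\,\ell(P)^t .$$
This also holds when $P$ is itself a selected square. Let $\cP$ consist of the maximal dyadic subsquares of $R$ with this property.
\end{proof}

We would like to erase the coefficient of $\phi$ on the squares where $\theta_\phi$ is large. This may create new such squares. We avoid the difficulty with a fixed point argument, so that the coefficient is erased according to the size of $\theta$ for the new mapping.

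\begin{proof}[Proof of Theorem \ref{regular}]
We may assume that $E$ lies in the interior of $R=[0,1)^2$, and that $\phi$ is principal, with coefficient $\mu$ vanishing outside $R$. Let $\tau$ be a probability measure on $\phi(E)$ with growth $t'$. Let $M$ be a large number, to be fixed below. No implicit constant will depend on $M$ or $n$.

{\bf Step 1: the fixed point.} Fix $n$. Consider the functions $a:R\to[0,1]$ that are constant on the dyadic squares of side $2^{-n}$. They form a finite dimensional cube. Let $\psi_a$ be the principal solution for $a\mu$, and put
$$\Phi(a)(z)=\min\Big\{1,\Big(2-\frac1M\max_Q\theta_{\psi_a}(Q)\Big)_+\Big\},$$
the maximum being over the dyadic squares with $z\in Q\subset R$ and $\ell(Q)\ge2^{-n}$. The map $\Phi$ is continuous, so by Brouwer's theorem it has a fixed point $a_n$. Write $\psi_n=\psi_{a_n}$.

Let $Q\subset R$ be dyadic with $\ell(Q)\ge2^{-n}$. If $\theta_{\psi_n}(Q)\ge2M$, then $\dbar\psi_n=0$ on $Q$. Otherwise we use $|\dbar\psi_n|^2\lesssim J_{\psi_n}$ and the Cauchy--Schwarz inequality. In both cases
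\begin{equation}\label{morrey}
\int_Q|\dbar\psi_n|\,dA\lesssim M\,\ell(Q)^{1+\beta}.
\end{equation}

{\bf Step 2: comparison with $\phi$.} The set $U_n=\{z\in R:a_n(z)\neq1\}$ is a finite union of dyadic squares with $\theta_{\psi_n}>M$. Lemma \ref{bad}, applied to $\psi_n$, gives $\H^t_\infty(\overline{U_n})\lesssim M^{-t'}$. By \eqref{content} for $\phi$, we can cover $\phi(U_n)$ by disks $D_i$ with
$$\sum_ir(D_i)^{t'}\lesssim M^{-\kappa},\qquad\kappa=\frac{t'^2}{Kt}.$$
Since $\tau$ has growth $t'<2$,
$$\tau(2D_i)+\int_{\C\setminus2D_i}\int_{D_i}\frac{dA(z)}{|z-y|^2}\,d\tau(y)\lesssim r(D_i)^{t'} .$$
So we can fix $M$, independently of $n$, in such a way that
$$G_n=\Big\{y\in\phi(E):\int_{\phi(U_n)}\frac{dA(z)}{|z-y|^2}\le1\Big\}$$
satisfies $\tau(G_n)\ge\frac12$.

The mapping $g_n=\psi_n\circ\phi^{-1}$ is principal and $K^2$-quasiconformal, and its dilatation $K_n(z)$ equals $1$ almost everywhere outside $\phi(U_n)$. We now use the classical modulus estimate of Teichm\"uller and Wittich \cite[Chapter V]{LV}. For $y\in G_n$, the image under $g_n$ of the ring $\{\rho<|z-y|<\rho'\}$ has modulus at most
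$$\frac1{2\pi}\int_{\rho<|z-y|<\rho'}\frac{K_n(z)}{|z-y|^2}\,dA(z)\le\log\frac{\rho'}\rho+K^2 .$$
For large $\rho'$ this image contains a round ring with radii $\delta_{g_n}(D(y,\rho))$ and $\rho'-O(1)$. Letting $\rho'\to\infty$, we get $\delta_{g_n}(D(y,\rho))\ge e^{-K^2}\rho$. By quasisymmetry,
$$|g_n(y)-g_n(y')|\gtrsim|y-y'|\qquad\text{for }y,y'\in G_n .$$
So the measures $\tau_n=(g_n)_*(\tau|_{G_n})$ have growth $t'$ uniformly in $n$. They are supported on $\psi_n(E)$, and have mass at least $\frac12$.

{\bf Step 3: the limit.} Along a subsequence, $\psi_n$ converges uniformly to a principal $K$-quasiconformal $\psi$, and $\dbar\psi_n\to\dbar\psi$ weakly in $L^2$. We may also assume that $\tau_n$ converges weakly. Its limit is a nonzero measure on $\psi(E)$ with growth $t'$, so $\H^{t'}(\psi(E))>0$. By \eqref{morrey}, $|\dbar\psi|\,dA$ has growth $1+\beta$. Hence $\psi=z+\cC(\dbar\psi)\in\Lip_\beta(\C)$ by Lemma \ref{cauchy}.
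\end{proof}

\section{The tangents of a saturating measure}\label{tangents}

Here we use the finiteness of the square function $I(\infty)$ to prove the following.

\begin{thm}\label{tangent}
Let $\nu$ be a saturating measure with growth $t\in(0,2)$. For $\nu$-almost every $x$ the following holds. If $r_n\to0$ and the measures $\nu_n(Y)=r_n^{-t}\nu(x+r_nY)$ converge weakly to $\tau\ne0$, then $\supp\tau$ contains a circle.
\end{thm}

\begin{proof}
Assume $\|\nu\|=1$. By Theorem \ref{identity},
$$\eta(Y)=\int_1^\infty\int_{Y\cap\Omega_s}|S\chi_{\Omega_s}|^2\,dA\,ds$$
is a finite measure, and it is absolutely continuous with respect to area. Since $\nu$ is singular, $\eta(D(x,r))=o(\nu(D(x,r)))=o(r^t)$ for $\nu$-almost every $x$. Fix such an $x$, and let $r_n$ and $\tau$ be as in the statement.

{\bf Step 1: the limit of the obstacle problems.} The partial balayage of $\nu_n$ is given by $u^n_s(z)=r_n^{-t}u_{sr_n^{t-2}}(x+r_nz)$. Let $\Omega^n_s=\{u^n_s>0\}$. For all $s_0,R>0$ and large $n$, a change of variables gives
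\begin{equation}\label{vanish}
\int_{s_0}^\infty\int_{\Omega^n_s\cap D(0,R)}|S\chi_{\Omega_s^n}|^2\,dA\,ds\le r_n^{-t}\eta(D(x,Rr_n))\to0 .
\end{equation}
Let $U$ be the logarithmic potential of $\nu_n$, with $\Delta U=-\nu_n$, and let $U_\rho$ be its average over disks of radius $\rho$. By the growth condition, $0\le U-U_\rho\le C\rho^t$ and $\Delta(U-U_\rho)\le C\rho^{t-2}-\nu_n$. Minimality then gives $u^n_s\lesssim s^{-t/(2-t)}$. Together with \eqref{bal}, the growth condition and convexity in $s$, this makes $u_s^n(z)$ locally equicontinuous on $\C\times(0,\infty)$.

Pass to a subsequence converging locally uniformly to $v_s(z)\ge0$. This function is continuous, and is convex and nonincreasing in $s$. With $O_s=\{v_s>0\}$,
$$-\tau\le\Delta v_s\le s-\tau\ \text{ in }\C,\qquad\Delta v_s=s-\tau\ \text{ in }O_s .$$
We have $4\partial^2(u^n_s-u^n_{s'})=sS\chi_{\Omega^n_s}-s'S\chi_{\Omega^n_{s'}}$. For $s<s'$, any compact subset of $O_{s'}$ lies in $\Omega^n_{s'}\subset\Omega^n_s$ for large $n$. So \eqref{vanish} gives
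\begin{equation}\label{hess}
\partial^2(v_s-v_{s'})=0\ \text{ in }O_{s'},\qquad s<s',
\end{equation}
first for almost all such pairs, and then for all of them by continuity. Since also $\Delta(v_s-v_{s'})=s-s'$ in $O_{s'}$, the quotient $(v_s-v_{s'})/(s'-s)$ equals $-|z|^2/4$ plus an affine function on each component of $O_{s'}$.

{\bf Step 2: the components are disks.} Call $s$ \emph{regular} if $s\mapsto v_s(z)$ is differentiable there for every $z$ with rational coordinates. All but countably many $s$ are regular. Let $s$ be regular, and let $G$ be a component of $O_s$. As $h\downarrow0$, the quotients $(v_{s-h}-v_s)/h$ decrease on $G$ to a function $P\ge0$ of the form $c-|z-a|^2/4$. So $G$ lies in the disk $D=\{P>0\}$.

Put $q_h=\chi_G\,(v_s-v_{s+h})/h$. This function is continuous and nonnegative, vanishes off $G$, and satisfies $\Delta q_h\ge-1$ in $G$. Hence $\Delta q_h\ge-1$ in $\C$. By convexity in $s$, the superharmonic functions $P-q_h$ are nonnegative in $D$ and decrease as $h\downarrow0$. They tend to $0$ at the rational points of $G$, and therefore almost everywhere in $D$. But they equal $P>0$ on $D\setminus G$. Thus $|D\setminus G|=0$. It follows that $\overline G=\overline D$ and
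\begin{equation}\label{cell}
v_s=0\ \text{ on }\partial D,\qquad\Delta v_s=s-\tau\ \text{ in }D .
\end{equation}

{\bf Step 3: a maximal disk.} Call a pair $(s,D)$ satisfying \eqref{cell} a \emph{cell}. Since $\tau\neq0$, the set $O_s$ is nonempty for small $s$, so there is a cell $(s_0,D(a,R_0))$. Put $m=s_0R_0^2$, and consider all cells $(s,D(a,R))$ with $s\ge s_0$ and $sR^2=m$. The mean of $v_s$ over $|z-a|=\rho$ is nonnegative and vanishes at $\rho=R$. So its left derivative at $R$ is nonpositive, which means that $\tau(D(a,R))\ge s\pi R^2=\pi m$. As $\tau$ has growth $t$, the radii $R$ are bounded below, and the values of $s$ are bounded above. By continuity, there is such a cell $(s,D)$, $D=D(a,R)$, with $s$ maximal.

We claim that $\partial D\subset\supp\tau$. Otherwise there is an open disk $V$, centered at a point $y\in\partial D$ and disjoint from $\supp\tau$. In $V$ the function $v_s$ is $C^1$ and nonnegative, so its gradient vanishes on $V\cap\partial D$. The function
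$$(z-a)\big(4\partial v_s-s(\overline z-\overline a)\big)+sR^2$$
is then holomorphic in $D\cap V$ and vanishes on the arc $V\cap\partial D$. Hence it is identically zero, and
\begin{equation}\label{pole}
4\partial^2v_s=\frac{sR^2}{(z-a)^2}\quad\text{in }D\cap V .
\end{equation}
Choose $z_1\in D\cap V$ with $v_s(z_1)>0$, and a regular $s'>s$ with $v_{s'}(z_1)>0$. By Step 2, the component of $O_{s'}$ containing $z_1$ gives a cell $(s',D')$, with $D'=D(a',R')$. As $v_{s'}=0$ on $\partial D$, we have $D'\subset D$. Thus $V$ contains $z_1\in D'$ and $y\notin D'$, so it meets $\partial D'$, and \eqref{pole} holds for this cell as well. Comparing the two formulas near $z_1$ by means of \eqref{hess}, we find $a'=a$ and $s'R'^2=m$. This contradicts the maximality of $s$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{extremal} and \ref{circles}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{extremal}]
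Clearly (b) implies (a).

Assume (c), and let $K>1$. Theorem \ref{equiv}(a) gives a nonzero $\nu_0\le\H^t|_F$ that is extremal for a $K$-quasiconformal $\phi$. By the upper density theorem and Egorov's theorem, we can restrict $\nu_0$ to a subset of positive measure on which it has growth $t$. Then $\H^{t'}(\phi(E))>0$ by \eqref{growth}, and Theorem \ref{regular} gives (b).

Assume (a). Since $E$ is a countable union of Borel sets of finite $\H^t$ measure, Frostman's Lemma provides a compact $F_1\subset E$ with $\H^t(F_1)<\infty$ and $\H^{t'}(\phi(F_1))>0$. By \eqref{measure}, the nonzero measure $Y\mapsto\H^{t'}(\phi(Y\cap F_1))$ is finite and absolutely continuous with respect to $\H^t|_{F_1}$. Choose a compact $F\subset F_1$ with $\H^t(F)>0$, on which its density is bounded below, and such that $\nu=\H^t|_F$ has growth $t$. For every closed disk $D$, \eqref{measure} gives
$$\nu(D)\lesssim\H^{t'}(\phi(F\cap D))\lesssim\delta_\phi(D)^{t'}\left(\frac{\nu(D)}{r(D)^t}\right)^{\frac{t'}{Kt}} .$$
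As $\frac1{t'}-\frac1{Kt}=\frac{K-1}{2K}$, this is \eqref{star}. By Theorem \ref{equiv}(b), $\nu$ is saturating.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circles}]
We have just found a compact $F\subset E$ such that $\nu=\H^t|_F$ is nonzero, saturating and of growth $t$. At $\nu$-almost every $x$ its upper $t$-density is positive. So there are $r_n\to0$ for which the measures $\nu_n$ of Theorem \ref{tangent} have a nonzero limit $\tau$. Every point of $\supp\tau$ is a limit of points of $(F-x)/r_n$, and Theorem \ref{tangent} applies.
\end{proof}

To prove Theorem \ref{main} we need a sufficient condition for removability. For $0\le\alpha<1$ define the outer measure
$$\Lambda_\phi^\alpha(Y)=\inf\sum_i\ell(Q_i)^\alpha\,\delta_\phi(Q_i),$$
where $\{Q_i\}$ runs over the covers of $Y$ by dyadic squares. The next lemma is Dol\v zenko's argument in the coordinate $\phi$; compare \cite{C}.

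\begin{lemma}\label{morera}
Let $0<\alpha<1$. If $E$ is compact and $\Lambda^\alpha_\phi(E)=0$ for every $K$-quasiconformal $\phi$, then $E$ is removable for $\alpha$-H\"older continuous $K$-quasiregular mappings.
\end{lemma}

\begin{proof}
Let $f\in\Lip_\alpha(\C)$ be $K$-quasiregular off $E$. By Stoilow's factorization, $f=h\circ\phi$, where $\phi$ is $K$-quasiconformal and $h$ is continuous on $\C$ and holomorphic off $\phi(E)$. Cover $E$ by dyadic squares $Q_i$ that meet $E$ and satisfy $\sum_i\ell(Q_i)^\alpha\delta_\phi(Q_i)<\varepsilon$. They are small if $\varepsilon$ is small. Cover a neighborhood of each $\phi(Q_i)$ by a bounded number of dyadic squares of side comparable to $\delta_\phi(Q_i)$. On each of these, $h$ oscillates by at most $C\ell(Q_i)^\alpha$. Finitely many of them cover a neighborhood of $\phi(E)$, and we keep the maximal ones, say $P_j$. For any rectangle $\Pi$ with sides parallel to the axes, Cauchy's theorem gives
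$$\Big|\int_{\partial\Pi}h\,dz\Big|\le\sum_j\Big|\int_{\partial(\Pi\cap P_j)}h\,dz\Big|\lesssim\sum_i\ell(Q_i)^\alpha\delta_\phi(Q_i)<\varepsilon .$$
By Morera's theorem $h$ is entire, so $f$ is $K$-quasiregular in $\C$.
\end{proof}

Note that for $0<\alpha<1$ we have
\begin{equation}\label{exponents}
1<d'<2,\qquad\alpha+\frac d{d'}=d .
\end{equation}

\begin{lemma}\label{mixed}
Let $0<\alpha<1$, let $E$ be compact with $\sigma$-finite $\H^d$ measure, and let $\phi$ be $K$-quasiconformal. If $\H^{d'}(\phi(E))=0$, then $\Lambda_\phi^\alpha(E)=0$.
\end{lemma}

\begin{proof}
We use Section \ref{holder} with $t=d$. By \eqref{exponents}, $\ell(Q)^\alpha\delta_\phi(Q)=\theta_\phi(Q)\,\ell(Q)^d$. Let $\cQ_0$ be a disjoint family of dyadic subsquares of a dyadic square $R$, and let $M>0$. Given $\cQ_j$, set aside its members with $\theta_\phi<2^jM$, and apply Lemma \ref{bad} to the others. This gives a family $\cQ_{j+1}$ with
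$$\sum_{Q\in\cQ_{j+1}}\ell(Q)^d\lesssim(2^jM)^{-d'}\delta_\phi(R)^{d'} .$$
A square of $\cQ_0$ has finitely many ancestors in $R$, so it is contained in a square that is set aside at some stage. Since $d'>1$, summing over $j$ gives
\begin{equation}\label{mix}
\Lambda^\alpha_\phi\Big(\bigcup_{Q\in\cQ_0}Q\Big)\lesssim M\sum_{Q\in\cQ_0}\ell(Q)^d+M^{1-d'}\delta_\phi(R)^{d'} .
\end{equation}
Now let $Y\subset E$ be a Borel set with $\H^d(Y)<\infty$. Cover $E$ by disjoint dyadic squares $R_i$, $i\ge1$, with $\sum_i\delta_\phi(R_i)^{d'}<\varepsilon$. Cover each $Y\cap R_i$ by disjoint dyadic subsquares of $R_i$ with $\sum\ell(Q)^d\lesssim\H^d(Y\cap R_i)+2^{-i}$. By \eqref{mix},
$$\Lambda_\phi^\alpha(Y)\lesssim M\big(\H^d(Y)+1\big)+M^{1-d'}\varepsilon .$$
Letting $\varepsilon\to0$ and then $M\to0$, we get $\Lambda^\alpha_\phi(Y)=0$. Countably many such $Y$ cover $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
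Suppose that $E$ is nonremovable. By Lemmas \ref{morera} and \ref{mixed}, $\H^{d'}(\phi(E))>0$ for some $K$-quasiconformal $\phi$. Theorem \ref{extremal} gives the set $F$.

Conversely, suppose that $F$ exists. By Theorem \ref{extremal} there is a $K$-quasiconformal $\psi\in\Lip_{d/d'}(\C)$ with $\H^{d'}(\psi(E))>0$. We conclude as in \cite{CU}. Let $\tau\ne0$ be a measure on $\psi(E)$ with growth $d'$, and let $f=(\cC\tau)\circ\psi$. This function is $K$-quasiregular off $E$. By Lemma \ref{cauchy} and \eqref{exponents}, it is H\"older continuous with exponent $(d'-1)\,d/d'=\alpha$. If it were quasiregular in $\C$, then $\cC\tau$ would belong to $W^{1,2}_{loc}$. This is impossible, because $\dbar\,\cC\tau=\tau$ is a nonzero singular measure.

Finally, consider $BMO$, where $d'=1$. A compact set is removable for analytic $BMO$ functions exactly when it has zero length \cite{K,Kr}, and $BMO$ is quasiconformally invariant \cite{R}. So $E$ is nonremovable if and only if $\H^1(\phi(E))>0$ for some $K$-quasiconformal $\phi$, and Theorem \ref{extremal} applies again.
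\end{proof}

\section{Proof of Theorem \ref{affine}}\label{last}

We begin by showing that thin rectangles are not extremal for \eqref{area}.

\begin{lemma}\label{thin}
Let $K>1$ and $Y_\eta=[-1,1]\times[-\eta,\eta]$. There is a function $\varepsilon(\eta)$, tending to $0$ as $\eta\to0$, such that $|\psi(Y_\eta)|\le\varepsilon(\eta)\,\eta^{1/K}|\psi(\D)|$ for all $K$-quasiconformal $\psi$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_n\to0$, $c>0$, and mappings $\psi_n$ fixing $0$ and $1$, with $|\psi_n(Y_{\eta_n})|\ge c\,\eta_n^{1/K}$. Let $A_n$ be the part of $Y_{\eta_n}$ where $J_{\psi_n}\ge\frac c8\,\eta_n^{1/K-1}$. Then $|\psi_n(A_n)|\ge\frac c2\,\eta_n^{1/K}$, so $|A_n|\gtrsim\eta_n$ by \eqref{area}. Along a subsequence, $\psi_n\to\psi$, and $\eta_n^{-1}\chi_{A_n}dA$ converges to a nonzero measure on $[-1,1]$ with growth $1$. By Lemma \ref{concentration} and \eqref{growth}, $\psi(\R)$ has dimension at least $\frac{2K}{K+1}=1+k$. But this dimension is at most $1+k^2$ by Smirnov's theorem \cite{Sm}.
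\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Let $0\le\alpha<1$, where $\alpha=0$ stands for both the bounded and the $BMO$ case. We first treat $A(x+iy)=x+i\eta y$, where $1/\eta$ is a large integer.

{\bf Step 1: a nonremovable set.} Divide $[-\frac12,\frac12]^2$ into $n^2$ equal squares, with centers $z_j$. Put
$$R=\frac1{2n},\qquad\rho=\sigma^KR,\qquad\rho'=\sigma R,$$
where $\sigma$ is determined by $n\sigma\rho^\alpha=4$. Then $\sigma\to0$ as $n\to\infty$. Take $n\ge1/\eta$ so large that $\sigma^K<\eta$. Let $E$ be the attractor of the maps $w\mapsto z_j+\rho w$.

We use the radial stretchings of \cite{A,C2}. Let $\phi_0$ be the identity, and define $\phi_{m+1}$ to be the identity outside the disks $D(z_j,R)$, and
$$\phi_{m+1}(z)=\begin{cases}z_j+(z-z_j)\left|\frac{z-z_j}R\right|^{\frac1K-1},&\rho\le|z-z_j|\le R,\\[3pt] z_j+\rho'\phi_m\big(\frac{z-z_j}\rho\big),&|z-z_j|\le\rho .\end{cases}$$
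Each $\phi_m$ is $K$-quasiconformal and $(\rho'/\rho)^m$-Lipschitz, and it lies within $2\rho'^m$ of the limit $\phi$. So $\phi\in\Lip_\beta(\C)$, where $\rho^\beta=\rho'$. The set $\phi(E)$ is the attractor of the maps $w\mapsto z_j+\rho'w$. It supports a probability measure $\tau$ with growth $s$, where $n^2\rho'^s=1$. Here $s<2$, and $\rho'^{\,s-1}=\rho^\alpha/2$ by the choice of $\sigma$. Hence $s>1$ and $\beta(s-1)>\alpha$. So $(\cC\tau)\circ\phi$ is bounded, nonconstant, $K$-quasiregular off $E$, and H\"older continuous with an exponent larger than $\alpha$. By Liouville's theorem, $E$ is nonremovable.

{\bf Step 2: its image is removable.} The set $A(E)$ is the attractor of the maps $w\mapsto Az_j+\rho w$. The disks $B_j=D(Az_j,\rho)$ are disjoint and lie in $Y_\eta\cap\D$. Split $Y_\eta$ into squares of side $2\eta$. In each of them, the $B_j$ occupy a proportion at most $C\sigma^{2K}/\eta$ of the area. Let $\psi$ be $K$-quasiconformal. By \eqref{area} in each square, and Lemma \ref{thin},
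$$\sum_j|\psi(B_j)|\lesssim\sigma^2\eta^{-1/K}|\psi(Y_\eta)|\le\sigma^2\varepsilon(\eta)\,|\psi(\D)| .$$
The Cauchy--Schwarz inequality now gives
$$\sum_j\rho^\alpha\delta_\psi(B_j)\le C(K)\,n\sigma\rho^\alpha\,\varepsilon(\eta)^{1/2}\,\delta_\psi(\D)\le\tfrac12\,\delta_\psi(\D),$$
if $\eta$ was chosen small enough in terms of $K$. Since $\psi$ is arbitrary, we can apply this in every disk of every generation. It follows that $\Lambda^\alpha_\psi(A(E))=0$. For $\alpha>0$, the set $A(E)$ is removable by Lemma \ref{morera}. For $\alpha=0$, all its $K$-quasiconformal images have zero length, so it is removable for $BMO$ and for bounded mappings.

{\bf Step 3: general $A$.} Fix one of the three classes. The linear automorphisms that send every nonremovable compact set to a nonremovable one form a semigroup $\mathcal G$, which contains all linear similarities. Suppose that $\mathcal G$ contains a map $A$ whose singular values have ratio $\kappa>1$. Then it contains every map with this ratio. As $O$ runs over the rotations, the ratio of $AOA$ takes every value in $[1,\kappa^2]$. By iteration, $\mathcal G$ contains all linear automorphisms. This contradicts Steps 1 and 2.
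\end{proof}

\begin{thebibliography}{ACMOU}

\bibitem[A]{A} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. 173 (1994), 37--60.

\bibitem[ACMOU]{ACMOU} K. Astala, A. Clop, J. Mateu, J. Orobitg, I. Uriarte-Tuero, \emph{Distortion of Hausdorff measures and improved Painlev\'e removability for quasiregular mappings}, Duke Math. J. 141 (2008), 539--571.

\bibitem[ACTUV]{ACTUV} K. Astala, A. Clop, X. Tolsa, I. Uriarte-Tuero, J. Verdera, \emph{Quasiconformal distortion of Riesz capacities and Hausdorff measures in the plane}, Amer. J. Math. 135 (2013), 17--52; arXiv:1002.1038.

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem[BHV]{BHV} R. Ba\~nuelos, M. Hormozi, A. Volberg, \emph{The Br\'ezis--Strauss decomposition and its applications}, arXiv:2612.06870.

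\bibitem[C]{C} A. Clop, \emph{Removable singularities for H\"older continuous quasiregular mappings in the plane}, Ann. Acad. Sci. Fenn. Math. 32 (2007), 171--178.

\bibitem[C2]{C2} A. Clop, \emph{Nonremovable sets for H\"older continuous quasiregular mappings in the plane}, Michigan Math. J. 55 (2007), 195--208.

\bibitem[CU]{CU} A. Clop, I. Uriarte-Tuero, \emph{Sharp nonremovability examples for H\"older continuous quasiregular mappings in the plane}, arXiv:0710.0234.

\bibitem[Da]{Da} G. David, \emph{Unrectifiable $1$-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana 14 (1998), 369--479.

\bibitem[Do]{Do} E. P. Dol\v zenko, \emph{On the removal of singularities of analytic functions}, Uspekhi Mat. Nauk 18 (1963), 135--142.

\bibitem[EH]{EH} A. Eremenko, D. H. Hamilton, \emph{On the area distortion by quasiconformal mappings}, Proc. Amer. Math. Soc. 123 (1995), 2793--2797.

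\bibitem[GR]{GR} F. W. Gehring, E. Reich, \emph{Area distortion under quasiconformal mappings}, Ann. Acad. Sci. Fenn. Ser. A I 388 (1966).

\bibitem[GS]{GS} B. Gustafsson, M. Sakai, \emph{Properties of some balayage operators, with applications to quadrature domains and moving boundary problems}, Nonlinear Anal. 22 (1994), 1221--1245.

\bibitem[K]{K} R. Kaufman, \emph{Hausdorff measure, BMO, and analytic functions}, Pacific J. Math. 102 (1982), 369--371.

\bibitem[KZ]{KZ} T. Kilpel\"ainen, X. Zhong, \emph{Removable sets for continuous solutions of quasilinear elliptic equations}, Proc. Amer. Math. Soc. 130 (2002), 1681--1688.

\bibitem[KM]{KM} P. Koskela, O. Martio, \emph{Removability theorems for quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. 15 (1990), 381--399.

\bibitem[Kr]{Kr} J. Kr\'al, \emph{Analytic capacity}, in Elliptische Differentialgleichungen (Rostock, 1977), 133--142.

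\bibitem[LSU]{LSU} M. T. Lacey, E. T. Sawyer, I. Uriarte-Tuero, \emph{Astala's conjecture on distortion of Hausdorff measures under quasiconformal maps in the plane}, Acta Math. 204 (2010), 273--292.

\bibitem[LV]{LV} O. Lehto, K. I. Virtanen, \emph{Quasiconformal Mappings in the Plane}, Springer, 1973.

\bibitem[M]{M} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[OSS]{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem[R]{R} H. M. Reimann, \emph{Functions of bounded mean oscillation and quasiconformal mappings}, Comment. Math. Helv. 49 (1974), 260--276.

\bibitem[Sm]{Sm} S. Smirnov, \emph{Dimension of quasicircles}, Acta Math. 205 (2010), 189--197.

\bibitem[T]{T} X. Tolsa, \emph{Bilipschitz maps, analytic capacity, and the Cauchy integral}, Ann. of Math. 162 (2005), 1243--1304.

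\bibitem[TU]{TU} X. Tolsa, I. Uriarte-Tuero, \emph{Quasiconformal maps, analytic capacity, and non linear potentials}, Duke Math. J. 162 (2013), 1503--1566.

\bibitem[Ur]{Ur} I. Uriarte-Tuero, \emph{Sharp examples for planar quasiconformal distortion of Hausdorff measures and removability}, Int. Math. Res. Not. (2008); arXiv:0707.1184.

\end{thebibliography}

\end{document}
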